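\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{defi}{Definition}[section]
\newtheorem{rmq}{Remark}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{How much memory does a recursive estimator need?\\
A characterization, with exact rates for non linear regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stochastic gradient and stochastic Gauss-Newton algorithms are asymptotically efficient when they converge to a regular parameter. We ask what any recursive estimator can achieve uniformly over a model, with $n$ observations and $s$ bits of memory. We answer this question up to factors $n^{o(1)}$, for every pseudo-metric loss and every model whose likelihood ratios and entropy are at most $n^{o(1)}$. The required sample size is the inverse of an explicit functional of the model. It is attained by an algorithm which only accumulates linear statistics and stores selected observations. For regression models with $q$ parameters and $\beta$ derivatives, the worst-case squared error is $\max\{1/n,\min\{(ns)^{-2\beta/(2\beta+q)},1/s\}\}$, against $1/n$ for least squares. For a single sigmoid neuron with Gaussian design in moderate dimension, it is $\max\{1/n,\min\{n^{-1/2},1/s\}\}$. In this last model, no recursive estimator matches least squares unless its memory is almost as large as the sample.
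\end{abstract}

\section{Introduction}

Our starting point is the regression model
\begin{equation}\label{model}
Y_i=f(X_i,\theta)+\xi_i,\qquad i=1,\dots,n,
\end{equation}
with independent and identically distributed observations, standard Gaussian errors independent of the design, and an unknown $\theta\in\Theta\subset\mathbb{R}^q$. Write $f_\theta=f(\cdot,\theta)$, and measure errors by the $L^2$ distance between regression functions. When $\Theta$ is compact and $f$ is bounded and Lipschitz in $\theta$, the least squares estimator has squared error $O(\ln n/n)$, uniformly in $\theta$ \citep[see][]{Geer}. This requires neither convexity nor identifiability, but the estimator uses the whole sample at once.

Recursive estimators read each observation once and keep only a small state. Examples are the averaged gradient algorithm \citep{PJ} and the stochastic Gauss-Newton recursion
\[
\theta_i=\theta_{i-1}+S_i^{-1}\phi_i\bigl(Y_i-f(X_i,\theta_{i-1})\bigr),\qquad
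S_i=S_{i-1}+\phi_i\phi_i^T,\qquad \phi_i=\nabla_\theta f(X_i,\theta_{i-1}).
\]
\citet{CGP} prove that regularized and averaged versions of this recursion have the same limit law as least squares. Their result holds at a regular parameter, on the event that the iterates converge to it. For convex problems, finite sample guarantees are also available \citep{Frostig,Jain}. The general question remains: can some recursive algorithm replace least squares, and if not, what is the best accuracy for a given amount of memory?

Inference with finite memory goes back to \citet{HC}. The survey of \citet{BOS} describes the determination of the trade-off between sample size and memory as a very difficult task in general. Lower bounds have been obtained for many particular problems: see \citet{Shamir}, \citet{Raz16} and \citet{SSV}, and more recently \citet{GHPS}, \citet{OpenAI} and \citet{WWD}.

Two lines of work apply to general classes of problems. \citet{Raz17} and \citet{GRT} give spectral and extractor conditions under which a small memory forces exponentially many observations. \citet{GKLR} extend them to labels with a small bias $\delta$. Their memory threshold is proportional to $1/\delta$, whereas storing an informative sample costs $1/\delta^2$. In the other direction, \citet{SVW} and \citet{Feldman} turn statistical query algorithms into algorithms with small memory. \citet{GLM} combine both directions and characterize noiseless learning with bounded memory, in one regime of parameters and up to polynomial factors. These general results do not determine rates of convergence.

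In this paper we determine the trade-off up to factors $n^{o(1)}$ for arbitrary models with bounded likelihood ratios and small entropy. We define a quantity $\gamma_s(\varepsilon)$ which depends only on the geometry of the likelihood ratios, and we prove that
\[
\text{sample size needed for accuracy $\varepsilon$ with $s$ bits}\ \approx\ 1/\gamma_s(\varepsilon).
\]
It plays for recursive estimators the role that the Hellinger distance plays in the theory of \citet{LeCam}. It is built from two terms, which correspond to two uses of memory: accumulating linear statistics, as gradient and Newton methods do, and storing observations. The lower bound shows that no other use of memory improves the rate. We then compute the resulting exponents for smooth regression models and for a single neuron. In both cases they can be strictly worse than those of least squares.

The main step is the lower bound, which is proved by an induction on time scales. Suppose that the likelihood ratio of the memory state is close to one on short blocks of observations. Then it has bounded moments on longer blocks. A martingale inequality shows that, for a state of only $s$ bits, bounded moments force the ratio to be close to one again.

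Section~\ref{sec:framework} introduces the framework and the algorithm. The general results are stated in Section~\ref{sec:results} and applied to regression in Section~\ref{sec:regression}. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:martingales} the martingale inequality.

\section{Framework}\label{sec:framework}

\subsection{The model}

Let $Z_1,\dots,Z_n$ be independent with law $P_\theta$ on a space $\mathcal{Z}$, where $\theta\in\Theta$. The loss is a pseudo-metric $\rho$ on $\Theta$, or on a larger set in which estimators take their values. This covers estimation of the parameter, prediction, estimation of functionals and testing.

\begin{defi}[Recursive estimator]
An $s$-bit recursive estimator is given by
\[
M_0=1,\qquad M_i=T_i(M_{i-1},Z_i,U)\in\{1,\dots,2^s\},\qquad \widehat\theta=T(M_n,U),
\]
where the maps $T_i,T$ are measurable and $U$ is a random seed independent of the data. It has accuracy $\varepsilon$ if $\mathbb{P}_\theta[\rho(\widehat\theta,\theta)\le\varepsilon]\ge2/3$ for every $\theta\in\Theta$.
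\end{defi}

The maps may depend on the model and on $n$, and their computational cost is not restricted. Any finite precision implementation of a stochastic gradient or Gauss-Newton algorithm is of this form, including versions with averaging, projections or restarts.

\subsection{Construction of the information functional}

A \emph{prior} is a probability measure $\nu$ on $\Theta$ with finite support. Let $P_0$ be a reference law, and suppose that the ratios $\ell_\theta=dP_\theta/dP_0$ exist and belong to $L^2(P_0)$. Put $h_\theta=\ell_\theta-1$. For an integer $s\ge1$, define
\begin{equation}\label{Gamma}
\Gamma_s(\nu,P_0)=\sup_{A}\int\|Ah_\theta\|^2\,d\nu(\theta)
+\sup_{E}\int\Bigl(\int_Eh_\theta^2\,dP_0-\frac{P_0(E)}{s}\Bigr)_+d\nu(\theta).
\end{equation}
Here $A$ runs over the orthogonal projections of $L^2(P_0)$ of rank at most $s$, and $E$ over the measurable subsets of $\mathcal{Z}$.

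The first term is the sum of the $s$ largest eigenvalues of the operator $\int h_\theta\otimes h_\theta\,d\nu$. It is the information per observation carried by the best $s$ linear statistics. The second term concerns the strategy of storing the observations which fall in $E$. The bracket is positive when $s$ such observations carry more than one unit of information about $\theta$. Without a memory constraint, both terms reduce to the average $\chi^2$ divergence.

We call $\nu$ \emph{$\varepsilon$-spread} if every set of $\rho$-diameter at most $\varepsilon$ has $\nu$-mass at most $1/2$. With $P_\nu=\int P_\theta\,d\nu$, we set
\[
\gamma_s(\varepsilon)=\inf\bigl\{\Gamma_s(\nu,P_\nu):\ \nu\text{ is $\varepsilon$-spread}\bigr\}.
\]

\subsection{Assumptions}

The characterization is stated under the following assumptions.
\begin{itemize}
\item[\textbf{(H1)}] There is $B\ge1$ such that $P_\theta\le BP_{\theta'}$ for all $\theta,\theta'\in\Theta$.
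\item[\textbf{(H2)}] The sets $\Theta$ and $\mathcal{Z}$ have at most $e^H$ elements each.
\end{itemize}
We will allow $B$ and $H$ to grow like a small power of $n$. Continuous models enter after rounding, and $H$ is then typically the dimension times $\ln n$. Section~\ref{sec:regression} does this for model \eqref{model}. The lower bound uses neither \textbf{(H2)} nor the full strength of \textbf{(H1)}.

\subsection{The algorithm}

Assume \textbf{(H1)} and \textbf{(H2)}, and fix $s$, $\varepsilon$ and $\gamma\in(0,1]$. A \emph{probe} consists of a mixture $P$ of the laws $P_\theta$, a radius $r\in[\sqrt\gamma/4,B]$, and an orthogonal projection $A$ of $L^2(P)$ of one of two kinds:
\begin{itemize}
\item $A$ has rank at most $s$;
\item $A$ is the multiplication by $\mathbf{1}_E$, where $P(E)\le4sr^2$.
\end{itemize}
With $\ell_\theta=dP_\theta/dP$, it defines a pseudo-distance $d_A(\theta,\theta')=\|A(\ell_\theta-\ell_{\theta'})\|$. Running a probe means accumulating $s$ linear statistics in the first case, and storing the observations which fall in $E$ in the second. This returns a point $\widetilde\theta$ within $d_A$-distance $r/2$ of the truth with high probability (Lemma~\ref{lemprobe}).

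A \emph{conflict} is an unordered pair $\{\theta,\theta'\}$ with $\rho(\theta,\theta')>\varepsilon$. Let $\cN(V)$ be the number of conflicts contained in $V\subset\Theta$. A probe \emph{exposes} $\theta\in V$ if
\[
\cN\bigl(\{\theta'\in V:d_A(\theta,\theta')\le r\}\bigr)\le\cN(V)/2 .
\]
A \emph{schedule} for $V$ is a list of probes such that the set $V^\circ$ of points of $V$ exposed by none of them satisfies $\cN(V^\circ)\le\cN(V)/2$. Lemma~\ref{lemschedule} constructs a schedule for each $V$.

\begin{defi}[Sketch-and-store algorithm]\label{defalgo}
Start with $V=\Theta$. As long as $\cN(V)>0$, perform the following epoch. Run the probes of the schedule for $V$ in order. After each one, form
\[
V'=\{\theta'\in V:d_A(\widetilde\theta,\theta')\le r/2\}.
\]
If $\cN(V')\le\cN(V)/2$, replace $V$ by $V'$ and end the epoch. If this never happens, replace $V$ by $V^\circ$. When $\cN(V)=0$, output any point of $V$, or an arbitrary point if $V$ is empty.
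\end{defi}

Remembering only the decisive outcomes of an elimination procedure is an idea of \citet{SVW}. Counting conflicts comes from active learning \citep{Dasgupta}.

\section{Convergence results}\label{sec:results}

\subsection{The characterization}

\begin{theo}\label{main}
For every $c\in(0,1]$ there are $\kappa>0$ and $n_0$ with the following property. Let $n\ge n_0$, $1\le s\le n^2$ and $\varepsilon>0$, and assume \textbf{(H1)} and \textbf{(H2)} with $B,H\le n^\kappa$.
\begin{itemize}
\item[(i)] If $\gamma_{\lceil n^cs\rceil}(\varepsilon)<n^{-1-c}$, then no $s$-bit recursive estimator has accuracy $\varepsilon/2$ with $n$ observations.
\item[(ii)] If $\gamma_s(\varepsilon)\ge n^{-1+c}$, then the sketch-and-store algorithm has accuracy $\varepsilon$ with $n$ observations and $n^cs$ bits.
\end{itemize}
\end{theo}

In particular, one algorithm is nearly optimal in every such model.

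\begin{cor}\label{universal}
In the setting of Theorem~\ref{main}, suppose that some $s$-bit recursive estimator has accuracy $\varepsilon/2$ with $n$ observations. Then the sketch-and-store algorithm has accuracy $\varepsilon$ with $n^{1+2c}$ observations and $n^{2c}s$ bits.
\end{cor}

\subsection{The lower and upper bounds}

The lower bound holds on any measurable space, in any dimension and for any reference law. We write $\E_0$ for expectations when the observations have law $P_0$.

\begin{theo}\label{lower}
For every $c\in(0,1]$ there are integers $k$ and $n_0$ with the following property. Let $n\ge n_0$, $s\ge1$, and let $S\ge n^cs$ be an integer. Suppose that
\[
\Gamma_S(\nu,P_0)\le n^{-1-c}\qquad\text{and}\qquad \E_0\bigl[\ell_\theta(Z)^k\bigr]\le n^{c/32}\ \text{ for all $\theta$ in the support of $\nu$}.
\]
Then, for every $s$-bit recursive estimator, the laws $\mathcal{L}_\theta$ and $\mathcal{L}_0$ of $(M_n,U)$ under $P_\theta$ and $P_0$ satisfy
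\[
\int\TV(\mathcal{L}_\theta,\mathcal{L}_0)\,d\nu(\theta)\le n^{-c/8}.
\]
If moreover $\nu$ is $\varepsilon$-spread, the estimator does not have accuracy $\varepsilon/2$.
\end{theo}

\begin{theo}\label{upper}
Assume \textbf{(H1)} and \textbf{(H2)}. Let $0<\gamma\le\min\{1,\gamma_s(\varepsilon)\}$ and $\bar H=H+\ln(8Bs/\gamma)$. For an absolute constant $C$, the sketch-and-store algorithm uses at most
\[
CB^2\bar H^3/\gamma\ \text{ observations}\qquad\text{and}\qquad CB^3\bar H^2s\ \text{ bits},
\]
and its output is within $\varepsilon$ of $\theta$ with probability at least $9/10$, for every $\theta\in\Theta$.
\end{theo}

\begin{rmq}
The two bounds differ by powers of $H$, so they match only when $H=n^{o(1)}$. In particular, Theorem~\ref{lower} does not recover the quadratic dependence on the dimension in \citet{Raz16}. The algorithm requires a known model and is not computationally efficient in general. We do not treat estimators which read the data several times.
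\end{rmq}

\section{Application to non linear regression}\label{sec:regression}

Consider model \eqref{model} with $|f|\le1$ and a known design law $P_X$. Take $\rho(\theta,\theta')=\|f_\theta-f_{\theta'}\|_{L^2(P_X)}$, and allow estimators with values in $L^2(P_X)$. Let $\varepsilon_n(s)$ be the infimum of the accuracies of $s$-bit recursive estimators with $n$ observations.

\subsection{Rounding}

Both examples below satisfy the following assumption.
\begin{itemize}
\item[\textbf{(H3)}] There are an $n^{-2}$-dense set $\Theta_n\subset\Theta$ and a function $\dot X$ of $X$ such that $\|f_\theta-\E[f_\theta(X)\mid\dot X]\|\le n^{-2}$ for all $\theta$. The size of $\Theta_n$ and the number of values of $\dot X$ are at most $\exp(n^{o(1)})$.
\end{itemize}
Let $\dot Y$ be $Y$ clipped at $\pm(1+3\sqrt{\ln n})$ and rounded to a multiple of $n^{-2}$. The \emph{rounded model} is the family of laws of $(\dot X,\dot Y)$ for $\theta\in\Theta_n$. It satisfies \textbf{(H1)} with $B=\exp(O(\sqrt{\ln n}))$, and \textbf{(H2)} with $H=n^{o(1)}$.

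Replacing $\theta$ by its neighbour in $\Theta_n$ changes the law of an observation by $O(n^{-2})$ in total variation. Conversely, redrawing $X$ from its conditional law given $\dot X$, and $Y$ uniformly in its cell, reproduces an original observation with the same error. Over $n$ observations these errors are $O(1/n)$. Hence both bounds apply to \eqref{model}, with $\gamma_s$ computed in the rounded model.

\subsection{Smooth models}

Let $\beta\ge1$ be an integer. Call the model \emph{$\beta$-smooth} if $\Theta=[0,1]^q$, the design lies in $[0,1]^p$, and the following hold. The partial derivatives of $f$ in $\theta$ up to order $\beta$ are continuous in $\theta$ and uniformly bounded, and $f$ is H\"older continuous in $x$, uniformly in $\theta$.

\begin{cor}\label{smooth}
For $a\in(0,1]$, put
\[
\alpha(a)=\min\Bigl\{1,\ \max\Bigl\{a,\ \frac{2\beta(1+a)}{2\beta+q}\Bigr\}\Bigr\}.
\]
Every $\beta$-smooth model satisfies $\varepsilon_n(\lceil n^a\rceil)^2\le n^{-\alpha(a)+o(1)}$. There is one $\beta$-smooth model, with uniform design on $[0,1]$, for which equality holds for all $a\in(0,1]$.
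\end{cor}

Letting $a$ tend to zero, we see that with $n^{o(1)}$ bits the worst-case squared error is at least $n^{-2\beta/(2\beta+q)-o(1)}$. This is a nonparametric rate, although the model has only $q$ parameters. To match least squares, $n^{\min\{1,q/(2\beta)\}+o(1)}$ bits are sufficient, and necessary in the worst case.

For twice differentiable models with at least four parameters, the memory may therefore have to be of order $n^{1-o(1)}$. This is compatible with the efficiency results of \citet{CGP}, which concern a fixed parameter. It shows that no modification of their algorithms with a state of size $n^{1-c}$ makes the rate $1/n$ uniform over all such models.

\subsection{A single neuron}

The same phenomenon occurs in a standard model. Let $X$ be a standard Gaussian vector of $\mathbb{R}^d$, and
\[
f(x,\theta)=\varsigma(\langle w,x\rangle+w_0),\qquad \varsigma(u)=\frac1{1+e^{-u}},\qquad \theta=(w,w_0),\quad\|\theta\|\le(\ln n)^2 .
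\]

\begin{cor}\label{neuron}
Suppose that $d/\ln n\to\infty$ and $d=n^{o(1)}$. Then, for all $a\in(0,1]$,
\[
\varepsilon_n(\lceil n^a\rceil)^2=n^{-\max\{1/2,\,a\}+o(1)} .
\]
The lower bound does not require $d=n^{o(1)}$.
\end{cor}

Here least squares attains $n^{-1+o(1)}$. A stochastic Gauss-Newton algorithm keeps $O(d^2)$ numbers, so it cannot beat $n^{-1/2+o(1)}$ uniformly, however it is tuned or initialized. The exponent $1/2$ is that of the gradient-type algorithm of \citet{KKKS}. The hard parameters in the proof are modelled on the statistical query lower bound of \citet{DDKWZ} for noisy halfspaces. The present bound holds for all algorithms with limited memory.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{lower}}

By conditioning on $U$, we may assume that the transitions are deterministic. We restrict $\Theta$ to the support of $\nu$. Set
\[
b=\lceil n^{c/32}\rceil,\quad D=\lceil32/c\rceil,\quad \bar k=\lceil16D/c\rceil,\quad k_l=2^{D-l}\bar k,\quad k=2k_0,\quad\tau=n^{-c/8}.
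\]
For an interval $J\subset\{1,\dots,n\}$, put $\mu_J=n^{-c/2}|J|/n$. Throughout, $n$ is larger than a constant which depends only on $c$.

The first lemma splits the likelihood ratios into a part with small energy and a part with small norm and small covariance.

\begin{lem}\label{lemsplit}
Let $\nu'$ be a prior and $\eta=\Gamma_S(\nu',P_0)$. View $h(z)=(h_\theta(z))_\theta$ as a vector of $L^2(\nu')$. Then $h=h'+h''$, where $h'(Z)$ and $h''(Z)$ are centered under $P_0$ and, for all $z$ and all $g\in L^2(\nu')$,
\[
\E_0\|h'(Z)\|^2\le\eta,\qquad\|h''(z)\|^2\le\frac4S,\qquad\E_0\langle g,h''(Z)\rangle^2\le\frac\eta S\|g\|^2 .
\]
\end{lem}

\begin{proof}
The operator $\E_0[h(Z)\otimes h(Z)]$ on $L^2(\nu')$ has the same nonzero eigenvalues as $\int h_\theta\otimes h_\theta\,d\nu'$ on $L^2(P_0)$. Let $\Pi$ be the projection on its $S$ leading eigenvectors. Then $\E_0\|\Pi h(Z)\|^2$ is the first term of $\eta$ in \eqref{Gamma}, and the remaining eigenvalues are at most $\eta/S$. Put
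\[
\chi(z)=\min\bigl\{1,S^{-1/2}\|h(z)\|^{-1}\bigr\}(I-\Pi)h(z),\qquad h''=\chi-\E_0\chi(Z).
\]
The two bounds on $h''$ follow. By orthogonality,
\[
\|h-\chi\|^2\le\|\Pi h\|^2+\bigl(\|h\|-S^{-1/2}\bigr)_+^2\le\|\Pi h\|^2+\bigl(\|h\|^2-1/S\bigr)_+ .
\]
Taking $E=\{z:\|h(z)\|^2>1/S\}$ in \eqref{Gamma} shows that the expectation of the last summand is at most the second term of $\eta$. Finally, $h'$ is the centered version of $h-\chi$.
\end{proof}

\begin{lem}\label{lemforget}
Let $J$ be an interval. For $i\in J$, let $W_i(\theta)\ge0$ be a function of $Z_1,\dots,Z_{i-1}$ such that $\E_0W_i(\theta)^{\bar k}\le2^D$ for every $\theta$. Let $M$ take at most $2^s$ values, and put
\[
R_\theta=\E_0\Bigl[\sum_{i\in J}W_i(\theta)h_\theta(Z_i)\Bigm|M\Bigr].
\]
Then $\nu\{\theta:\E_0|R_\theta|>\tau\}\le\mu_J$.
\end{lem}

\begin{proof}
Suppose that this set has mass larger than $\mu_J$, and let $\nu'$ be $\nu$ conditioned on it. Then $\int\E_0|R_\theta|\,d\nu'>\tau$. Write $N=|J|$. Both integrands in \eqref{Gamma} are nonnegative and $\nu'\le\nu/\mu_J$, so
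\[
\eta=\Gamma_S(\nu',P_0)\le n^{-c/2}/N .
\]
With $K=n^{c/16}$ and the decomposition of Lemma~\ref{lemsplit}, write
\[
W_ih(Z_i)=(W_i-K)_+h(Z_i)+(W_i\wedge K)h'(Z_i)+(W_i\wedge K)h''(Z_i),
\]
where products are taken pointwise in $\theta$. Each of the three terms is a martingale difference in $L^2(\nu')$. We bound their contributions to $\E_0\|R\|$, which dominates $\int\E_0|R_\theta|\,d\nu'$.

Since $\E_0h_\theta^2\le n$ and $K^{\bar k-2}\ge n^{31}$, orthogonality of martingale differences bounds the first contribution by
\[
\bigl(N2^DK^{2-\bar k}n\bigr)^{1/2}\le2^{D/2}n^{-14}.
\]
In the same way, the second is at most $K\sqrt{N\eta}\le Kn^{-c/4}$. For the third, apply Theorem~\ref{martingale} with $\Delta=4K^2/S$ and $\Lambda=K^2\eta/S$. This gives the bound
\[
K\sqrt{\frac sS\bigl(2N\eta+4\ln(1+2N)\bigr)}\le Kn^{-c/2}\sqrt{2+4\ln(1+2n)} .
\]
The total is $O(n^{-3c/16})$, which is less than $\tau$. This is a contradiction.
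\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For $0\le l\le D$, the \emph{blocks of level $l$} are the nonempty sets
\[
\{jb^l+1,\dots,(j+1)b^l\}\cap\{1,\dots,n\},\qquad j\ge0 .
\]
Since $b^D\ge n$, there is a single block of level $D$. Given a block $J$ and a state $u$, start the recursion from $u$ at the beginning of $J$, and let $M_J$ be the state at the end of $J$. Denote its laws under $P_\theta$ and $P_0$ by $P_\theta^J(u,\cdot)$ and $P_0^J(u,\cdot)$.

We construct, by induction on the level $l$ of $J$, functions $L_\theta^J(u,\cdot)\ge0$. For all $u$ and $\theta$, the variable $L=L^J_\theta(u,M_J)$ will have the following properties.
\begin{itemize}
\item[(a)] We have $L=1+\E_0[\sum_{i\in J}W_i^J(\theta)h_\theta(Z_i)\mid M_J]$. Here $W_i^J(\theta)\ge0$ is a function of $u$ and of the observations of $J$ preceding $Z_i$, and $\E_0W^J_i(\theta)^{\bar k}\le2^l$.
\item[(b)] We have $\E_0|L-1|\le\tau$ and $\E_0L^{k_l}\le1+1/(2b)$.
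\end{itemize}
By (a), $Q_\theta^J(u,v)=L_\theta^J(u,v)P_0^J(u,v)$ is a Markov kernel. It will be close to the true kernel:
\begin{itemize}
\item[(c)] For all $u$, \ $\int\TV\bigl(P_\theta^J(u,\cdot),Q_\theta^J(u,\cdot)\bigr)d\nu(\theta)\le(3n^{2/\bar k})^l\mu_J$.
\end{itemize}

\medskip\noindent\textbf{Step 1: a provisional ratio.}
We first define a variable $\widetilde L\ge0$ which satisfies (a) and
\begin{equation}\label{moment}
\E_0\widetilde L^{2k_l}\le n^{c/32}.
\end{equation}
If $l=0$ and $J=\{i\}$, take $\widetilde L=\E_0[\ell_\theta(Z_i)\mid M_J]$, with weight $1$. Then \eqref{moment} follows from the moment assumption and Jensen's inequality.

If $l\ge1$, let $I_1,\dots,I_m$, with $m\le b$, be the consecutive blocks of level $l-1$ which form $J$. Let $U_0=u$, and let $U_j$ be the state at the end of $I_j$. Put
\[
L_j=L_\theta^{I_j}(U_{j-1},U_j),\qquad G_j=L_1\cdots L_j,\qquad G_0=1,\qquad\widetilde L=\E_0[G_m\mid U_m].
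\]
By (b) and successive conditioning,
\begin{equation}\label{product}
\E_0G_j^{k_{l-1}}\le\bigl(1+1/(2b)\bigr)^b\le2\qquad(j\le m).
\end{equation}
Since $k_{l-1}=2k_l$, this gives \eqref{moment}.

Given $(U_{j-1},U_j)$, the observations of $I_j$ are independent of the other variables $U_{j'}$. Property (a) for $I_j$ can therefore be written
\[
L_j-1=\E_0\Bigl[\sum_{i\in I_j}W_i^{I_j}(\theta)h_\theta(Z_i)\Bigm|U_1,\dots,U_m\Bigr].
\]
Now $G_m-1=\sum_jG_{j-1}(L_j-1)$, and $G_{j-1}$ is a function of $U_1,\dots,U_{j-1}$. Conditioning on $U_m=M_J$ shows that $\widetilde L$ has the representation (a), with weights $G_{j-1}W_i^{I_j}(\theta)$ for $i\in I_j$. Conditioning on the past of $I_j$ and using \eqref{product}, their moments of order $\bar k$ are at most $2\cdot2^{l-1}$.

\medskip\noindent\textbf{Step 2: correction.}
Let $\mathcal{B}(u)=\{\theta:\E_0|\widetilde L-1|>\tau\}$. By Lemma~\ref{lemforget}, $\nu(\mathcal{B}(u))\le\mu_J$. For $\theta\in\mathcal{B}(u)$, set $L=1$, with zero weights. For other $\theta$, set $L=\widetilde L$. This removal of exceptional parameters is in the spirit of the truncated paths of \citet{Raz17}.

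Property (a) and the first part of (b) now hold. For $\theta\notin\mathcal{B}(u)$, the Cauchy-Schwarz inequality and \eqref{moment} give
\[
\E_0L^{k_l}-1\le k_l\,\E_0\bigl[|L-1|(L\vee1)^{k_l-1}\bigr]
\le k_l\sqrt{\tau\,\E_0(L\vee1)^{2k_l-1}}
\le k_0\sqrt{\tau(1+n^{c/32})}.
\]
This is $O(n^{-3c/64})$, hence at most $1/(2b)$, which proves (b).

\medskip\noindent\textbf{Step 3: comparison with the true kernel.}
For $l=0$, the two kernels coincide when $\theta\notin\mathcal{B}(u)$, so (c) holds. Let $l\ge1$. For $\theta\notin\mathcal{B}(u)$ we have
\[
Q_\theta^J(u,\cdot)=(Q_\theta^{I_1}\cdots Q_\theta^{I_m})(u,\cdot),\qquad\text{while}\qquad P_\theta^J=P_\theta^{I_1}\cdots P_\theta^{I_m}.
\]
Let $e_j(u',\theta)\le1$ be the total variation distance between $P_\theta^{I_j}(u',\cdot)$ and $Q_\theta^{I_j}(u',\cdot)$. Replacing the factors one at a time, the left-hand side of (c) is at most
\[
\mu_J+\sum_{j=1}^m\int\E_0\bigl[G_{j-1}\,e_j(U_{j-1},\theta)\bigr]d\nu(\theta).
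\]
Under $P_0$, the state $U_{j-1}$ does not depend on $\theta$. So H\"older's inequality, \eqref{product} and (c) for $I_j$ bound the $j$-th term by
\[
2\bigl((3n^{2/\bar k})^{l-1}\mu_{I_j}\bigr)^{1-1/\bar k}\le2n^{2/\bar k}(3n^{2/\bar k})^{l-1}\mu_{I_j},
\]
where we used $\mu_{I_j}\ge n^{-2}$. Since $\sum_j\mu_{I_j}=\mu_J$, property (c) follows.

\medskip\noindent\textbf{Conclusion.}
Apply (b) and (c) to the block of level $D$. Since $2D/\bar k\le c/8$,
\[
\int\TV(\mathcal{L}_\theta,\mathcal{L}_0)\,d\nu\le3^Dn^{c/8-c/2}+\tau/2\le\tau .
\]
If $\nu$ is $\varepsilon$-spread, each ball of radius $\varepsilon/2$ has mass at most $1/2$. The probability that $\rho(\widehat\theta,\theta)\le\varepsilon/2$, averaged over $\nu$, is then at most $1/2+\tau<2/3$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

In this subsection, $C$ denotes absolute constants. By \textbf{(H1)}, the ratios $\ell_\theta$ with respect to any mixture lie in $[0,B]$, so that $d_A\le B$.

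\begin{lem}\label{lemschedule}
Every $V\subset\Theta$ with $\cN(V)>0$ has a schedule of at most $|\Theta|$ probes, whose radii satisfy $\sum_jr_j^{-2}\le128\bar H/\gamma$.
\end{lem}

\begin{proof}
Start with an empty list, so that $V^\circ=V$. As long as $\cN(V^\circ)>\cN(V)/2$, we add a probe as follows.

Let $\nu$ be the law of a random endpoint of a uniformly chosen conflict of $V^\circ$. A set of diameter at most $\varepsilon$ contains at most one endpoint of each conflict, so $\nu$ is $\varepsilon$-spread. Take $P=P_\nu$. One of the two terms of $\Gamma_s(\nu,P)$ is at least $\gamma/2$. Hence
\[
\int\bigl(\|Ah_\theta\|^2-t_0\bigr)_+d\nu\ge\gamma/2,
\]
where either $A$ has rank at most $s$ and $t_0=0$, or $A$ is the multiplication by $\mathbf{1}_E$ and $t_0=P(E)/s$.

Let $F(t)=\nu^{\otimes2}\{d_A^2>t\}$. Since $h_\theta=\int(\ell_\theta-\ell_{\theta'})\,d\nu(\theta')$, Jensen's inequality gives $\int_{t_0}^\infty F(t)\,dt\ge\gamma/2$. With $t_1=\max\{t_0,\gamma/4\}$, we get $\int_{t_1}^{B^2}F(t)\,dt\ge\gamma/4$. As $\ln(B^2/t_1)\le2\bar H$, there is $t\in[t_1,B^2]$ such that
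\[
tF(t)\ge\frac{\gamma}{8\bar H}.
\]
Put $r=\sqrt t/2$. Then $(P,A,r)$ is a probe, and we add it to the list.

Let $e$ be the $\nu$-mass of the points that it exposes. If two points are not exposed, their balls of radius $r$ each contain more than half of the conflicts of $V$. These balls therefore intersect, and the two points are within distance $2r$. Thus $F(t)\le2e$, and
\[
r^{-2}\le64\bar He/\gamma .
\]
In particular $e>0$, so $V^\circ$ loses at least one point. Moreover, a proportion at least $e$ of the conflicts of $V^\circ$ have an exposed endpoint, so $\cN(V^\circ)$ is multiplied by at most $1-e$. The masses $e$ of all the probes but the last therefore sum to at most $\ln2$, and their total is at most $2$.
\end{proof}

\begin{lem}\label{lemprobe}
A probe can be run with $CB^2\bar H/r^2$ observations and $CB^3\bar H^2s$ bits, so that under each $P_\theta$ it returns $\widetilde\theta\in\Theta$ with $d_A(\widetilde\theta,\theta)\le r/2$, except with probability $e^{-10\bar H}$.
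\end{lem}

\begin{proof}
We use medians of means. Let $\mathcal{G}$ be the set of functions $A(\ell_{\theta_1}-\ell_{\theta_2})$ with $\theta_1,\theta_2\in\Theta$. Take $\lceil30\bar H\rceil$ groups of $N=\lceil6400B^2/r^2\rceil$ observations. For $g\in\mathcal{G}$, the variable $g(Z)$ has mean $\langle g,\ell_\theta\rangle$ and variance at most $B\|g\|^2$. Its average over a group is therefore within $r\|g\|/8$ of this mean with probability at least $0.99$.

We now summarize each group so that, with probability at least $0.99$, all these averages can be recovered within $r\|g\|/8$.
\begin{itemize}
\item If $A$ has rank at most $s$, let $(\psi_j)$ be an orthonormal basis of its range. By Markov's inequality, with probability at least $0.99$ all the values $|\psi_j(Z_i)|$ in the group are at most $10\sqrt{BsN}$. Clip the values at this level, round them to multiples of $r/(8\sqrt s)$, and accumulate their sum for each $j$. This takes $C\bar Hs$ bits and gives the required precision.
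\item If $A$ is the multiplication by $\mathbf{1}_E$, every $g\in\mathcal{G}$ vanishes outside $E$. The expected number of observations of the group in $E$ is at most $NBP(E)\le CB^3s$. Store them, up to one hundred times this bound. This takes $CB^3\bar Hs$ bits and, unless the bound is exceeded, gives the averages exactly.
\end{itemize}
Let $\widehat m(g)$ be the median over the groups of the recovered averages. By Hoeffding's inequality and $|\mathcal{G}|\le e^{2H}$, except with probability $e^{-10\bar H}$,
\[
|\widehat m(g)-\langle g,\ell_\theta\rangle|\le r\|g\|/4\qquad\text{for all }g\in\mathcal{G}.
\]
Return any $\widetilde\theta$ which satisfies these inequalities in place of $\theta$, or an arbitrary point if there is none. On the above event, the choice $g=A(\ell_{\widetilde\theta}-\ell_\theta)$ gives $\|g\|^2=\langle g,\ell_{\widetilde\theta}-\ell_\theta\rangle\le r\|g\|/2$.
\end{proof}

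\begin{proof}[Proof of Theorem \ref{upper}]
Each epoch at least halves $\cN(V)$, so there are at most $3H+1$ epochs. By the two lemmas, an epoch uses at most $CB^2\bar H^2/\gamma$ observations. We pad all epochs to this length.

For each finished epoch, we record either the index of the probe which ended it together with $\widetilde\theta$, or the fact that no probe did. These $C\bar H^2$ bits determine $V$ and its schedule. With the time index, they also determine the current probe and the position within it. The memory of Lemma~\ref{lemprobe} is reused from one probe to the next.

At most $(3H+1)e^H$ probes are run, each on fresh observations, so all of them succeed with probability at least $9/10$. On this event the true $\theta$ stays in $V$. Indeed, if $\theta\in V$, then $\theta\in V'$ after each probe, and $V'$ is contained in the ball of radius $r$ around $\theta$. A probe which exposes $\theta$ therefore ends the epoch. If no probe ends it, then $\theta\in V^\circ$. At the end $V$ contains no conflict, so its diameter is at most $\varepsilon$.
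\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{universal}}

Take $\kappa=c/(32k)$, with $k$ given by Theorem~\ref{lower}. In case (i), there is an $\varepsilon$-spread prior with $\Gamma_{\lceil n^cs\rceil}(\nu,P_\nu)\le n^{-1-c}$. Since $\ell_\theta^k\le B^k\le n^{c/32}$, Theorem~\ref{lower} applies.

For (ii), apply Theorem~\ref{upper} with $\gamma=n^{-1+c}$, and note that $CB^3\bar H^3\le n^c/2$ for large $n$. In Corollary~\ref{universal}, part (i) gives $\gamma_{\lceil n^cs\rceil}(\varepsilon)\ge n^{-1-c}$, and we apply Theorem~\ref{upper} in the same way. \qed

\subsection{Upper bounds in Corollaries \ref{smooth} and \ref{neuron}}

Assumption \textbf{(H3)} holds in both cases, by taking grids with polynomially small mesh and clipping the Gaussian design at $\pm\ln n$. The logarithms of the cardinalities are $O(\ln n)$ in the first case and $O(d\ln n)$ in the second.

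\begin{lem}\label{lemregression}
Let $\nu$ be a prior on $\Theta_n$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of the covariance operator $\Sigma$ of $f_\theta$ under $\nu$. In the rounded model,
\[
\Gamma_S(\nu,P_\nu)\ge\max\Bigl\{\frac{\lambda_1+\dots+\lambda_S}{4},\ \frac{\tr\Sigma}{4}-\frac1S\Bigr\}-O(n^{-2}).
\]
\end{lem}

\begin{proof}
The operator $\mathcal{J}g=\E_{P_\nu}[\dot Yg\mid\dot X]$, from $L^2(P_\nu)$ to $L^2(P_X)$, has norm at most $2$ by the conditional Cauchy-Schwarz inequality. The law of $\dot X$ does not depend on $\theta$, so
\[
\mathcal{J}h_\theta=\E_\theta[\dot Y\mid\dot X]-\int\E_{\theta'}[\dot Y\mid\dot X]\,d\nu(\theta').
\]
This is within $O(n^{-2})$ of $f_\theta-\int f_{\theta'}\,d\nu(\theta')$. Hence $\Sigma$ is within $O(n^{-2})$, in trace norm, of $\mathcal{J}(\int h_\theta\otimes h_\theta\,d\nu)\mathcal{J}^*$. The first bound follows from the first term of \eqref{Gamma}. The second follows from the second term with $E=\mathcal{Z}$.
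\end{proof}

Let $\varepsilon^2=n^{-\alpha}$, where $\alpha>0$ is smaller than the claimed exponent. Let $S=\lfloor n^{a-c}\rfloor$ with $c>0$ small. By Theorem~\ref{upper}, it suffices to prove that $\gamma_S(\varepsilon)\ge n^{-1+c}$.

If $\nu$ is $\varepsilon$-spread, two independent draws from $\nu$ are at distance more than $\varepsilon/2$ with probability at least $1/2$. Thus $\tr\Sigma\ge\varepsilon^2/16$. When $\alpha<a$, the second bound of Lemma~\ref{lemregression} concludes. In the remaining cases we use the first bound.

For a $\beta$-smooth model, consider the functions $\partial_\theta^jf(\cdot,t)$, where $|j|<\beta$ and $t$ runs over a grid whose mesh is a small multiple of $\varepsilon^{1/\beta}$. They span a space of dimension $m=O(\varepsilon^{-q/\beta})$. By Taylor's formula, every $f_\theta$ is within $\varepsilon/8$ of this space. Hence $\lambda_1+\dots+\lambda_m\ge\varepsilon^2/32$, and
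\[
\lambda_1+\dots+\lambda_S\ge\min\{1,S/m\}\,\varepsilon^2/32 .
\]
This suffices when $\alpha<\min\{1,2\beta(1+a)/(2\beta+q)\}$.

For the neuron, let $\Pi$ be the projection on affine functions. As in \citet{KKKS}, the inequality $(\varsigma(u)-\varsigma(v))^2\le\frac14(\varsigma(u)-\varsigma(v))(u-v)$ gives
\[
\|f_\theta-f_{\theta'}\|^2\le\tfrac14\|\theta-\theta'\|\,\|\Pi(f_\theta-f_{\theta'})\| .
\]
Therefore $\lambda_1+\dots+\lambda_{d+1}\ge\tr(\Pi\Sigma)\ge\varepsilon^4/(16\ln^4n)$. Since $d+1\le S$, this suffices when $\alpha<1/2$. \qed

\subsection{Lower bounds in Corollaries \ref{smooth} and \ref{neuron}}

In both models, $\varepsilon_n(s)^2\ge1/(16n)$ for every $s$ and large $n$. To see this, take two parameters at distance $1/(2\sqrt n)$ and apply Pinsker's inequality. For the other bounds, we apply Theorem~\ref{lower} to the unrounded model, with $a<1$, $s=\lceil n^a\rceil$, $S=\lceil n^cs\rceil$ and $c>0$ small. We will use the inequality
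\begin{equation}\label{tail}
(x-1/S)_+\le(Sx)^j,\qquad x\ge0,\quad j\ge1 .
\end{equation}

\medskip\noindent\textbf{The smooth model.}
Let $\psi$ be a $C^\infty$ function with compact support in $(0,1)^q$, with values in $[0,1]$ and maximum $1$. Choose disjoint cubes in $[0,1]^q$ with sides $1/(2l^2)$, $l\ge1$. Split the $l$-th cube into $m_l=2^{lq}$ cubes of side $\delta_l=2^{-l-1}l^{-2}$, with lower corners $t_{l,j}$. With $v_l=\delta_l^\beta/l$, define
\[
f(x,\theta)=\sum_{l\ge1}\sum_{j=1}^{m_l}v_l\,\psi\Bigl(\frac{\theta-t_{l,j}}{\delta_l}\Bigr)\cos(2\pi jx).
\]
The terms have disjoint supports in $\theta$, and their $C^\beta$ norms tend to zero with $l$. The function is H\"older in $x$ with exponent $\min\{1,\beta/q\}$. So the model is $\beta$-smooth.

Fix $\alpha>\max\{a,2\beta(1+a)/(2\beta+q)\}$. Choose $l$ such that $v=v_l$ satisfies $v^2=n^{-\alpha+o(1)}$. Then $m=m_l=n^{\alpha q/(2\beta)+o(1)}$. The model contains the functions $v\cos(2\pi jx)$, $1\le j\le m$, which are at mutual distance $v$. The uniform prior $\nu$ on them is $v/2$-spread.

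The law of $Y$ does not depend on $j$. Let $P_0$ be the product of the laws of $X$ and $Y$. With $\varphi$ the standard Gaussian density,
\[
\ell_j(x,y)=u(jx,y),\qquad u(t,y)=\frac{\varphi(y-v\cos2\pi t)}{\int_0^1\varphi(y-v\cos2\pi t')\,dt'} .
\]
The function $u(\cdot,y)$ is periodic with mean one, and
\[
|\partial_tu|\le v\,\omega(y),\qquad\omega(y)=2\pi(|y|+1)e^{2|y|+1}.
\]
Hence $|h_j|\le v\,\omega(y)$. Every moment of $\omega(Y)$ is bounded uniformly in $v\le1$. This gives the moment assumption of Theorem~\ref{lower}. As $Sv^2=n^{a+c-\alpha+o(1)}$, inequality \eqref{tail} with a large exponent shows that the second term of $\Gamma_S$ is $o(n^{-2})$.

For the first term, expand $u(t,y)-1=\sum_{p\ne0}u_p(y)e^{2\pi\mathrm{i}pt}$. The Cauchy-Schwarz inequality and Parseval's identity give $\sum_p\|u_p\|\le Cv$. For each $p\neq0$, the functions $e^{2\pi\mathrm{i}pjx}$ are orthonormal as $j$ varies. Thus, for all real coefficients $z_j$,
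\[
\Bigl\|\sum_jz_jh_j\Bigr\|\le Cv\Bigl(\sum_jz_j^2\Bigr)^{1/2}.
\]
All the eigenvalues of $\int h_j\otimes h_j\,d\nu$ are therefore at most $C^2v^2/m$. The first term of $\Gamma_S$ is at most $C^2Sv^2/m$, which is $o(n^{-1-c})$ for small $c$. Theorem~\ref{lower} gives $\varepsilon_n(s)\ge v/4$. \qed

\medskip\noindent\textbf{The neuron.}
Fix $\alpha$ with $\max\{1/2,a\}<\alpha<1$, and put $t=\sqrt{2\alpha\ln n}$. For a unit vector $u$, the function
\[
f_u(x)=\varsigma\bigl(10\ln n\,(\langle u,x\rangle-t)\bigr)
\]
belongs to the model when $n$ is large. It satisfies $f_u\le\mathbf{1}\{\langle u,x\rangle>t-1\}+n^{-10}$.

Let $u_1,\dots,u_j$ be a fixed number of unit vectors whose pairwise inner products are at most $v\ge0$. Expanding the product below and applying the Gaussian tail bound to sums of the variables $\langle u_i,X\rangle$, we obtain
\begin{equation}\label{caps}
\E\prod_{i=1}^jf_{u_i}(X)\le n^{-\alpha j/(1+(j-1)v)+o(1)} .
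\end{equation}

Put $\delta=\sqrt{20\ln n/d}$, which tends to zero. Two independent uniform unit vectors satisfy $|\langle u,u'\rangle|>\delta$ with probability at most $2n^{-10}$. So there are $m=n^4$ unit vectors $u_i$ with $|\langle u_i,u_{i'}\rangle|\le\delta$ for $i\ne i'$. Let $\nu$ be uniform on the corresponding parameters. We have $\|f_u\|^2\ge\frac14\mathbb{P}[\langle u,X\rangle>t]=n^{-\alpha+o(1)}$. Together with \eqref{caps} for $j=2$, this shows that $\nu$ is $\varepsilon$-spread for some $\varepsilon^2=n^{-\alpha+o(1)}$.

Let $P_0$ be the law under which $Y$ is standard Gaussian and independent of $X$. Then $\ell_u=\exp(yf_u-f_u^2/2)$, so $\E_0\ell_u^k\le e^{k^2/2}$. Expanding $h_u$ in Hermite polynomials of $\langle u,x\rangle$ gives
\[
\langle h_u,h_{u'}\rangle=\E\bigl[e^{f_uf_{u'}}-1\bigr]=K(\langle u,u'\rangle),\qquad K(v)=\sum_{p\ge0}c_pv^p,
\]
with $c_p\ge0$ and $K(1)\le2$. Let $p_0=\lceil4\ln n/\ln(1/\delta)\rceil$, which is $o(\ln n)$. For fixed $v\in(0,1)$, the inequality $e^x-1\le2x$ on $[0,1]$ and \eqref{caps} give
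\[
\sum_{p<p_0}c_p\le v^{-p_0}K(v)\le n^{-2\alpha/(1+v)+o(1)} .
\]
As $v$ is arbitrary, this sum is at most $n^{-2\alpha+o(1)}$.

The first term of $\Gamma_S$ is the sum of the $S$ largest eigenvalues of the matrix $m^{-1}(K(\langle u_i,u_{i'}\rangle))_{i,i'}$. The powers $p<p_0$ contribute a positive semidefinite matrix with trace $\sum_{p<p_0}c_p$. The other powers contribute a matrix of operator norm at most $2/m+2\delta^{p_0}\le4n^{-4}$. The first term is thus at most $n^{-2\alpha+o(1)}+4Sn^{-4}$, which is $o(n^{-1-c})$ for small $c$.

For the second term, fix $E$, and let $I$ be the set of indices for which the bracket in \eqref{Gamma} is positive. The integral is at most
\[
\frac{|I|}{m}\,\E_0\bigl(g_I-1/S\bigr)_+,\qquad g_I=\frac1{|I|}\sum_{i\in I}h_{u_i}^2 .
\]
If $|I|\le n^2$, this is at most $2n^{-2}$. Otherwise, use $h_u^2\le f_u(x)(|y|+1)^2e^{2|y|}$ and expand $g_I^j$ for a fixed $j$. Among the $j$-tuples of indices, those with exactly $j'$ distinct entries form a proportion $O(|I|^{j'-j})$. By \eqref{caps} with $v=\delta$, each of them contributes at most $n^{-\alpha j'+o(1)}$. Hence $\E_0g_I^j\le n^{-\alpha j+o(1)}$. By \eqref{tail}, the integral is at most $n^{(a+c-\alpha)j+o(1)}$, which is $o(n^{-2})$ for large $j$.

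Theorem~\ref{lower} applies and gives $\varepsilon_n(s)^2\ge n^{-\alpha+o(1)}$. \qed

\section{A useful result on martingales}\label{sec:martingales}

The next theorem bounds the part of a vector martingale that $s$ bits can retain. It is related to the bounds on Fisher information under quantization of \citet{BHO}. The proof combines the trace exponential method \citep{AW,Tropp} with an inequality of \citet{Delyon}.

\begin{theo}\label{martingale}
Let $\phi_1,\dots,\phi_N$ be martingale differences for a filtration $(\mathcal{F}_i)$, with values in a Euclidean space. Suppose that for some $\Delta>0$, $\Lambda\ge0$ and all vectors $g$,
\[
\|\phi_i\|^2\le\Delta,\qquad\E\bigl[\langle g,\phi_i\rangle^2\mid\mathcal{F}_{i-1}\bigr]\le\Lambda\|g\|^2 .
\]
Then, for every random variable $M$ with at most $2^s$ values,
\[
\E\Bigl\|\E\Bigl[\sum_{i=1}^N\phi_i\Bigm|M\Bigr]\Bigr\|\le\sqrt{s\bigl(2N\Lambda+\Delta\ln(1+2N)\bigr)} .
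\]
\end{theo}

\begin{proof}
Put $R=2N\Lambda+\Delta\ln(1+2N)$, $V_i=\sum_{j\le i}\phi_j\otimes\phi_j$ and $\Psi_i=\tr(e^{V_i/\Delta}-I)$.

\medskip\noindent\textbf{Bounding the quadratic variation.}
Since $\|\phi_i\|^2\le\Delta$, we have $e^{\phi_i\otimes\phi_i/\Delta}\preceq I+2\phi_i\otimes\phi_i/\Delta$. The Golden-Thompson inequality, $\tr e^{X+Y}\le\tr(e^Xe^Y)$ for symmetric $X$ and $Y$, gives
\[
\Psi_i\le\Psi_{i-1}+\frac2\Delta\bigl\langle\phi_i,(e^{V_{i-1}/\Delta}-I)\phi_i\bigr\rangle+2 .
\]
Hence $\E\Psi_i\le(1+2\Lambda/\Delta)\E\Psi_{i-1}+2$, and $\E\Psi_N\le2Ne^{2N\Lambda/\Delta}$. As $e^{\|V_N\|_{op}/\Delta}\le1+\Psi_N$, Jensen's inequality yields $\E\|V_N\|_{op}\le R$.

\medskip\noindent\textbf{Bounding the conditional expectation.}
For all real $x$, we have $e^{x-x^2/6}\le1+x+x^2/3$. Indeed, the logarithm of the right-hand side minus that of the left-hand side vanishes at zero, and its derivative is $x^3/(9+9x+3x^2)$. Let $\Phi=\sum_i\phi_i$. For a fixed unit vector $g$ and $t>0$, successive conditioning and $\sum_i\langle g,\phi_i\rangle^2\le\|V_N\|_{op}$ give
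\[
\E\exp\Bigl(t\langle g,\Phi\rangle-\frac{t^2}6\|V_N\|_{op}-\frac{t^2}3N\Lambda\Bigr)\le1 .
\]
For each value $v$ of $M$, let $g_v$ be a unit vector in the direction of $\E[\Phi\mid M=v]$. Summing over $v$ shows that the expectation above, with $g_M$ in place of $g$, is at most $2^s$. By Jensen's inequality,
\[
\E\bigl\|\E[\Phi\mid M]\bigr\|=\E\langle g_M,\Phi\rangle\le\frac{s\ln2}t+\frac t6(R+2N\Lambda)\le\frac{s\ln2}t+\frac{tR}3 .
\]
The minimum over $t$ is $2\sqrt{sR\ln2/3}\le\sqrt{sR}$.
\end{proof}

\end{document}
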